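\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\id}{id}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quR}{Question}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\newtheorem*{maincor}{Corollary \ref{cor:main}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Sofic groups with two conjugacy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we construct infinite, finitely generated sofic groups whose conjugacy growth is bounded. More precisely, we prove that every countable torsion-free sofic group embeds in a finitely generated sofic group with exactly two conjugacy classes. This is the sofic version of a theorem of Osin.
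\end{abstract}
\maketitle

\section{Introduction}

In this paper we ask how few conjugacy classes an infinite, finitely generated group can have if it is approximable by finite groups. For a group $G$ with finite generating set $X$, write $\B_{G,X}(n)$ for the ball of radius $n$ and $C_{G,X}(n)$ for the set of conjugacy classes meeting it. Ciobanu, Cox and Martino \cite{CCM} proposed to study the gap between the two resulting growth functions through the quotient
\begin{equation}\label{ratio}
\frac{|C_{G,X}(n)|}{|\B_{G,X}(n)|}.
\end{equation}
We are concerned with the widest possible gap, where the numerator is bounded.

The usual finiteness conditions rule this out. By Landau's theorem a large finite group has many conjugacy classes, so an infinite residually finite group has infinitely many. Soluble groups and linear groups of exponential growth even have exponential conjugacy growth \cite{BC,BCLM}. On the other hand, Ivanov \cite[Theorem 41.2]{Olbook} found infinite, finitely generated groups with finitely many conjugacy classes, and Osin \cite{Osin10} proved that every countable torsion-free group embeds in a finitely generated group with exactly two. Hull and Osin \cite{HO} later described all conjugacy growth functions.

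A group is \emph{sofic} if it can be approximated by finite symmetric groups in the Hamming metric. Soficity is preserved by amalgams, and hence by HNN extensions, over amenable subgroups \cite{ES11,Pau}. So the construction of Higman, Neumann and Neumann \cite{HNN} yields infinite sofic groups with two conjugacy classes, but these are never finitely generated. Osin achieves finite generation by small cancellation over relatively hyperbolic groups, and this gives no control of soficity. Indeed, there are torsion-free non-sofic groups \cite{FF}, even hyperbolic ones \cite{ST}, so some of Osin's groups are not sofic; see also \cite{Ersoy}. To our knowledge, no infinite, finitely generated group with finitely many conjugacy classes was known to be sofic. Our main result is that Osin's embedding theorem for torsion-free groups holds within the class of sofic groups.

\begin{mainthm}
Every countable torsion-free sofic group embeds in a finitely generated, torsion-free sofic group with exactly two conjugacy classes.
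\end{mainthm}

\begin{maincor}
There are continuum many pairwise non-isomorphic finitely generated sofic groups $G$ of exponential growth such that $|C_{G,X}(n)|=2$ for every finite generating set $X$ and every $n\ge1$. None of them is locally embeddable into finite groups.
\end{maincor}

As in \cite{Osin10}, we deal with one element $g$ at a time: we add a letter $t$ conjugating $g$ to a fixed element $a$, and then set $t$ equal to a word $w$ in the old generators. The difficulty is that arbitrarily many such relations must be approximately satisfied by a fixed number of permutations. In Section \ref{sec:sofic} we find words $k_i$, in a free group $K$ of rank four, whose values can be prescribed independently of each other. The words $w$ will be built from the $k_i$. Changing the permutations which represent $K$ also changes $g$, so the resulting system of equations is circular. We break the circularity with a random height function, which allows us to solve the equations from the bottom up. In Sections \ref{sec:relhyp} and \ref{sec:main} we carry out Osin's construction in such a way that a height function always exists.

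\section{Preliminaries}

\subsection{Sofic groups and models}
Permutations and measure-preserving transformations act on the right, and null sets are ignored. Fix a non-principal ultrafilter on $\mathbb N$. Given non-empty finite sets $V_n$, let $V$ be their ultraproduct with its Loeb probability measure, and let $\cS(V)$ be the group of transformations of $V$ induced by sequences of permutations of the $V_n$. A countable group is sofic if and only if it embeds in some $\cS(V)$ \cite{ES05}. Residually sofic groups and direct limits of sofic groups are sofic \cite{ES06}.

\begin{defn}
A \emph{model} of a standard probability space $\Omega$ is an ultraproduct $V$ as above with a measure-preserving map $\pi:V\to\Omega$. Let $g$ be a measure-preserving automorphism of $\Omega$. A \emph{lift of $g$ over} a measurable set $\Omega'\subseteq\Omega$ is the restriction $\hat g$ to $\pi^{-1}(\Omega')$ of an element of $\cS(V)$, such that $\pi(v\hat g)=\pi(v)g$. To \emph{amplify} a model is to replace each $V_n$ by $V_n\times Y_n$, for non-empty finite sets $Y_n$, and each lift $\hat g$ already chosen by $\hat g\times\id$.
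\end{defn}

Lifts may be composed, inverted and restricted. Every measurable subset of $V$ agrees, up to a null set, with an ultraproduct of subsets of the $V_n$. Hence lifts of $g$ over finitely many disjoint sets combine to a lift over their union. We also need the following standard facts; compare \cite{EL,Pau}.

\begin{lem}\label{lem:model}
Let $(V,\pi)$ be a model of $\Omega$.
\begin{enumerate}[(i)]
\item Every measure-preserving automorphism $g$ of $\Omega$ has a lift.
\item Given finitely many lifts of the identity, there are partitions of the sets $V_n$ such that the given lifts are induced by permutations preserving every part, and every sequence of permutations preserving every part induces a lift of the identity.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathcal P_1,\mathcal P_2,\dots$ be increasingly fine finite Borel partitions which together separate the points of $\Omega$, and represent the $\pi^{-1}(\mathcal P_k)$ by increasingly fine partitions $\mathcal P_{k,n}$ of $V_n$. Fix $k$. In (i), corresponding parts of $\pi^{-1}(\mathcal P_k)$ and $\pi^{-1}(\mathcal P_kg)$ have equal measure, so they are matched by permutations of $V_n$ up to an error tending to $0$. In (ii), the given permutations can be made to preserve the parts of $\mathcal P_{k,n}$ by changes on a proportion of points tending to $0$. In both cases we now let $k$ tend to infinity slowly enough with $n$, along the ultrafilter.
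\end{proof}

\subsection{Relatively hyperbolic groups}\label{prel:relhyp}
All our relatively hyperbolic groups are torsion-free and finitely generated, with finitely generated peripheral subgroups. The trivial group counts as cyclic.

Let $G$ be hyperbolic relative to $H_1,\dots,H_r$, and let $\cX$ be its cusped space \cite{GM08}. This is a locally finite hyperbolic graph, obtained from a Cayley graph by attaching a horoball to each coset $xH_i$. The \emph{depth} of a point is its distance to $G\subseteq\cX$. If $h\in H_i$ has word length $|h|\ge1$ in $H_i$, then $x$ and $xh$ are joined by a \emph{standard} geodesic of their horoball. It consists of two vertical segments of length $\log_2|h|+O(1)$, joined by at most three horizontal edges.

A non-trivial element $f$ which is not conjugate into any $H_i$ is \emph{loxodromic}. It translates along a quasi-geodesic through the points $f^n$, which we call its axis, with endpoints $f^{\pm}$. The stabiliser of $f^+$ is the unique maximal cyclic subgroup containing $f$. Since $G$ is torsion-free, no element of $G$ takes $f^-$ to $f^+$.

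A subgroup $E$ is \emph{relatively quasiconvex} if, on geodesics with both endpoints in $E$, the points of bounded depth lie within a bounded distance of $E$; see \cite{Hr} for equivalent definitions. We will use the following known results.

\begin{thm}[{\cite[Theorem 2.40]{Osin06}, \cite[Theorems 1.1 and 1.3]{Yang}}]\label{thm:change}
Let $J,Z\le G$, where $Z$ is free of finite rank.
\begin{enumerate}[(i)]
\item Suppose that $G$ is hyperbolic relative to $J$, and that $Z$ is malnormal and relatively quasiconvex, with all non-trivial elements loxodromic. Then $G$ is hyperbolic relative to $\{J,Z\}$, and relatively quasiconvex subgroups remain so.
\item Suppose that $G$ is hyperbolic relative to $\{J,Z\}$. Then $G$ is hyperbolic relative to $J$, and relatively quasiconvex subgroups which meet all conjugates of $Z$ trivially remain relatively quasiconvex.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite{Osin07,GM08}, \cite[Section 2]{AGM}, \cite[Theorem 7.19]{DGO}}]\label{thm:fill}
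Let $G$ be hyperbolic relative to $H_1,\dots,H_r$. There is a $\delta$ such that, for each finite $T\subseteq G$, the following holds whenever the subgroups $N_i\unlhd H_i$ avoid a sufficiently large finite subset of $G\setminus\{1\}$. The quotient $\overline G$ of $G$ by the normal closure of the $N_i$ contains the groups $\overline H_i=H_i/N_i$ and is hyperbolic relative to them. Its cusped space is the corresponding quotient of $\cX$ (with loops and multiple edges removed) and is $\delta$-hyperbolic. The set $T$ injects into $\overline G$. If all $\overline H_i$ are torsion-free, then so is $\overline G$.
\end{thm}

\section{A criterion for soficity}\label{sec:sofic}

\subsection{Words with independent values}
Let $K$ be the free group on $x_1,y_1,x_2,y_2$. For $j\ge1$, the positive words
$$U_j(x,y)=xy^{100j+1}xy^{100j+2}\cdots xy^{100j+100}$$
are not proper powers, and together they satisfy $C'(1/6)$. Put $u_j=U_j(x_1,y_1)$ and $v_j=U_j(x_2,y_2)$, and for $i\ge1$ define
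\begin{equation}\label{ki}
k_i=u_{5i+1}v_{5i+1}\,u_{5i+2}v_{5i+2}\cdots u_{5i+5}v_{5i+5}.
\end{equation}

\begin{lem}\label{lem:finite}
Let $\Phi$ be a finite $K$-set, let $Z$ be a non-empty finite set, and let $\sigma_{i,p}\in\Sym(Z)$ for $1\le i\le d$ and $p\in\Phi$. Then there is a non-empty finite set $Y$ and a labelling of the edges of the Schreier graph of $\Phi$ by elements of $\Sym(Z\times Y)$ with the following property: for all $i$ and $p$, the product of the labels along the path which starts at $p$ and reads $k_i$ is $\sigma_{i,p}\times\id_Y$.
\end{lem}
\begin{proof}
We begin with the commutator trick of Neumann--Neumann and Hall \cite{NN,Hall61}. After replacing $Z$ by $Z\times\{0,1\}$, each $\sigma_{i,p}$ is even and so is a commutator. Thus there is a list $\alpha_1,\dots,\alpha_r\in\Sym(Z)$ such that each $\sigma_{i,p}$ equals $[\alpha_s,\alpha_{s'}]$ for some $s\ne s'$. Let $Z'=Z^{\Z/2^{r+2}\Z}$ and let $\rho$ be the cyclic shift of coordinates. Let $\phi\in\Sym(Z')$ act as $\alpha_s$ on the coordinate $2^s$, for $1\le s\le r$, and trivially on the others.

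A conjugate $\phi_s$ of $\phi$ by a power of $\rho$ acts as $\alpha_s$ on the coordinate $0$, and affects only the coordinates $2^j-2^s$ with $1\le j\le r$. For $s\ne s'$ these sets of coordinates meet only in $0$. So $[\phi_s,\phi_{s'}]$ acts as $[\alpha_s,\alpha_{s'}]$ on the coordinate $0$ and trivially elsewhere. Hence each $\sigma_{i,p}\times\id\in\Sym(Z')$ can be written as
\begin{equation}\label{five}
\rho^{m_1}\phi^{n_1}\rho^{m_2}\phi^{n_2}\cdots\rho^{m_5}\phi^{n_5},
\end{equation}
with exponents depending on $i$ and $p$. A path reading some $u_j$ or $v_j$ is one of the ten factors of at most one path reading some $k_i$. Comparing \eqref{ki} with \eqref{five}, our task is to prescribe a power $\rho^{m(j,p)}$ along each path $u_j(p)$ reading $u_j$ from $p$, for finitely many $j$, and similarly for $v_j$ and $\phi$.

Let $\Delta$ be the presentation complex whose generators are the $x_1$-edges and $y_1$-edges of $\Phi$, and whose relators are these words $u_j(p)$. Suppose that two cyclic permutations of relators begin with a common subword which is at least a sixth of one of them. Reading the letters $x_1,y_1$, we see that they have the same $j$ and start at the same position of $u_j$. They start with the same edge, so they also have the same $p$. Thus $\Delta$ is a finite $C'(1/6)$ complex without proper powers or repeated relators, and in particular is aspherical.

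By \cite{Wise,Agol} the group $\pi_1\Delta$ is virtually compact special, and so it is good in the sense of Serre \cite{MZ}. In particular, every class in $H^2(\Delta;\langle\rho\rangle)$ vanishes in some finite cover. So there is a finite cover, with vertex set $Y_1$, on which the $2$-cochain $u_j(p)\mapsto\rho^{m(j,p)}$ becomes the coboundary of a $1$-cochain $\kappa$. Label the edge $e$ by
$$(z,y)\mapsto(z\,\kappa(y,e),\;y e)\qquad(z\in Z',\ y\in Y_1),$$
where $(y,e)$ is the lift of $e$ from $y$ to $ye$. The product of the labels along $u_j(p)$ is then $\rho^{m(j,p)}\times\id$. Do the same for the $v_j$ and $\phi$, obtaining a set $Y_2$, and let all labels act on $Z'\times Y_1\times Y_2$.
\end{proof}

\begin{prop}\label{prop:hall}
Suppose that $K$ acts on $\Omega$ through a free, measure-preserving action of an amenable quotient $\overline K$. Let $\Omega'$ be a $K$-invariant subset, and let $\hat k_1,\dots,\hat k_d$ be lifts of $k_1,\dots,k_d$ over $\Omega'$ in some model. For every $\eps>0$, after amplifying the model, there are lifts of $x_1,y_1,x_2,y_2$ over $\Omega'$ on which each word $k_i$, $i\le d$, takes the value $\hat k_i$ outside a set of measure $\eps$.
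\end{prop}
\begin{proof}
By the Rokhlin lemma of Ornstein and Weiss \cite{OW} there are finitely many disjoint towers $\bigsqcup_{p\in\Phi}Bp\subseteq\Omega'$, each with a finite shape $\Phi\subseteq\overline K$, such that all of $\Omega'$ but a set of measure $\eps$ is covered by the sets $Bp$ with $p$ \emph{interior}. Here $p$ is interior if the paths reading $k_1,\dots,k_d$ from $p$ stay in $\Phi$.

Consider one tower and put $W=\pi^{-1}(B)$, which is a model of $B$ after normalising the measures. Choosing a lift of each $p\in\Phi$ identifies the preimage of the tower with $\Phi\times W$. For interior $p$ we then have $(p,w)\hat k_i=(pk_i,w\sigma_{i,p})$, where $\sigma_{i,p}$ is a lift of the identity of $B$. Choose partitions of the sets $W_n$ as in Lemma \ref{lem:model}(ii).

Add edges to the subgraph spanned by $\Phi$ in the Cayley graph of $\overline K$, so that $\Phi$ becomes a $K$-set, and put $\sigma_{i,p}=\id$ when $p$ is not interior. Apply Lemma \ref{lem:finite} to each part of $W_n$, and let $Y_n$ be the product of the sets $Y$ obtained from all parts and all towers. After amplifying by the $Y_n$, each edge $e$ has a label $\tau_e$ which is a lift of the identity of $B$. If $e$ is an original edge, from $p$ to $px$, lift the letter $x$ over $Bp$ by $(p,w)\mapsto(px,w\tau_e)$. Elsewhere choose any lift. Then $k_i$ takes the value $\hat k_i$ over $Bp$ whenever $p$ is interior.
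\end{proof}

\subsection{Height functions}
From now on $A$ is a finitely generated, torsion-free sofic group, $a\in A$ is non-trivial, and $L$ is a free group of rank two. Let $X$ consist of a finite generating set of $A$ together with the bases of $K$ and $L$.

\begin{defn}\label{def:pres}
A presentation
\begin{equation}\label{pres}
P=\langle\, A*K*L,\ t_1,\dots,t_m \mid t_j^{-1}g_jt_j=a,\ \ t_j=w_j\quad(1\le j\le m)\,\rangle,
\end{equation}
in which some of the letters $t_j$ are designated as \emph{inner}, is \emph{admissible} if:
\begin{enumerate}[(i)]
\item each $g_j$ is a non-empty word in $X$, the inner letters $t_i$ with $i<j$, and their inverses, and $g_j$ contains no letter of $L$ when $t_j$ is inner;
\item each $w_j$ is a product of words in the letters of $L$ and of factors $k_i$, and no $k_i$ is used as a factor twice in the whole list $w_1,\dots,w_m$.
\end{enumerate}
We write $J$ for the subgroup of $P$ generated by $A$, $K$ and the inner letters.
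\end{defn}

\begin{defn}\label{def:height}
Let $Q$ be a quotient of $P$. A \emph{height function} on $Q$ is a homomorphism $\chi:E\to\Z$, defined on a subgroup $E\le Q$, whose kernel contains the image of $J$, and which has the following property. For each $j$ there is a $c_j\ge1$ such that, for every proper (possibly empty) prefix $q$ of the word $g_j^{c_j}$:
\begin{enumerate}
\item[(H1)] $q^{-1}g_j^{c_j}q\in E$;
\item[(H2)] $w_j$ has a prefix $p$, immediately followed by one of the factors $k_i$, such that $q^{-1}p\in E$ and $\chi(q^{-1}p)=1$.
\end{enumerate}
\end{defn}

We will solve each relation at its highest point. This idea comes from the theory of staggered and reducible presentations \cite{Howie}; see \cite{Son} for soficity results in that setting. What allows us to treat any number of relations is Proposition \ref{prop:hall}.

\begin{thm}\label{thm:criterion}
Let $P$ have an admissible presentation. Let $Q$ be a quotient of $P$ in which $A$ embeds and the image of $K$ is amenable. Suppose that $Q$ has a height function $\chi:E\to\Z$ such that $A\cap qEq^{-1}$ is cyclic for every $q\in Q\setminus E$. Then the map $P\to Q$ factors through a sofic group.
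\end{thm}

To set up the proof, fix $N\ge1$. Let $\Omega_1$ be the set of functions $\xi:Q\to\Z/N\Z$ satisfying $\xi(qe)=\xi(q)+\chi(e)$ for all $q\in Q$ and $e\in E$. We give it the measure for which the values on different cosets $qE$ are uniform and independent. The group $Q$ acts by $(\xi g)(q)=\xi(gq)$, and so it acts freely on
$$\Omega=\Omega_1\times[0,1]^Q,$$
preserving the measure. The \emph{level} $\lambda(\omega)\in\{0,\dots,N-1\}$ of a point $\omega\in\Omega$ with first coordinate $\xi$ is $\xi(1)$. It is uniformly distributed, and
\begin{equation}\label{level}
\lambda(\omega e)\equiv\lambda(\omega)+\chi(e)\pmod N\qquad(e\in E).
\end{equation}
In particular, the level is $J$-invariant.

\begin{lem}\label{lem:A}
There is a model $V$ of $\Omega$ and a homomorphism $A\to\cS(V)$ which sends each element of $A$ to a lift of that element.
\end{lem}
\begin{proof}
As an $A$-space, $\Omega$ is a countable product of Bernoulli shifts and of one further factor for each double coset $AqE$. The double coset $E$ gives $\Z/N\Z$ with the trivial action, which we can add at the end by multiplying the model by $\Z/N\Z$. Any other double coset gives the space of functions $\xi:A\to\Z/N\Z$ with $\xi(hz)=\xi(h)+c$, where $\langle z\rangle=A\cap qEq^{-1}$ and $c=\chi(q^{-1}zq)$. If $z=1$, this is a Bernoulli shift. Otherwise its measure is a weak limit of factors of a Bernoulli shift: cut each coset $h\langle z\rangle$ into intervals at independent points of small density, and choose an independent initial value on each interval.

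Labelling a sofic approximation of $A$ at random gives an action of $A$ on some $V$, by elements of $\cS(V)$, with an equivariant measure-preserving map to $[0,1]^A$ \cite{EL}. Hence there are equivariant maps on $V$ whose distributions converge weakly to the required one. Each of them is determined by countably many functions on $V$, and these are represented by functions on the $V_n$. A diagonal argument gives an equivariant map with the limiting distribution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $\eps>0$. We will choose $N$, and extend the lifts of Lemma \ref{lem:A} to all generators in \eqref{pres}, in such a way that the $2m$ displayed relations hold outside a set of measure $O(\eps)$. The implied constant depends only on the presentation. Since $Q$ acts freely on $\Omega$, a word which is non-trivial in $Q$ moves almost every point of the model. A diagonal argument with $\eps\to0$ then gives a homomorphism from $P$ to some $\cS(V)$ whose kernel lies in that of $P\to Q$, as required.

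\emph{Choice of parameters.} Let $\Pi_j$ be the set of proper prefixes of $g_j^{c_j}$, and put
$$\mu_j(\omega)=\max_{q\in\Pi_j}\lambda(\omega q).$$
If $t_j$ is inner then $\Pi_j\subseteq J$, and so $\mu_j=\lambda$. Let $D\ge1$ bound all the numbers $|\chi(q^{-1}g_j^{c_j}q)|$ with $q\in\Pi_j$. Call $\omega$ \emph{good} if $D\le\lambda(\omega q)<N-D$ for all $j$ and all $q\in\Pi_j$. Fix an integer $r>1/\eps$, and take $N$ so large that the points which are not good have measure at most $\eps/r$.

Each $g_j$ has infinite order in $Q$, being conjugate to $a$. By Rokhlin's lemma, all of $\Omega$ but a set of measure $2\eps$ is measurably partitioned into \emph{$j$-strings} $\omega,\omega g_j,\dots,\omega g_j^{r-1}$ consisting of good points. We claim that
\begin{equation}\label{interval}
\text{on each $j$-string, every set of the form $\{\mu_j\le h\}$ is an interval.}
\end{equation}
Let $l$ be the length of $g_j$, and let $\nu(s)$ be the level reached after reading $s$ letters of $g_jg_jg_j\cdots$ from $\omega$, where $0\le s<(r-1+c_j)l$. By (H1), \eqref{level} and goodness, $\nu(s+c_jl)-\nu(s)$ depends only on $s$ modulo $l$. So $\nu$ is monotone on each residue class modulo $c_jl$. Now $\mu_j(\omega g_j^n)$ is the maximum of $\nu$ on $[nl,(n+c_j)l)$, and this interval contains exactly one integer from each residue class. Thus $n\mapsto\mu_j(\omega g_j^n)$ is a maximum of monotone functions, which proves \eqref{interval}.

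For good $\omega$, read $w_j$ from $\omega$. Among its factors $k_i$ which start at a point of greatest level, take the first, and call this factor, together with its starting point, the \emph{pivot} of $(j,\omega)$. By (H2) and \eqref{level},
\begin{equation}\label{pivot}
\text{the level of the pivot of $(j,\omega)$ is greater than $\mu_j(\omega)$.}
\end{equation}
By Definition \ref{def:pres}(ii), a factor $k_i$ with a given starting point is read for only one pair $(j,\omega)$.

\emph{Construction of the lifts.} Lift $A$ as in Lemma \ref{lem:A}, and lift the letters of $L$ arbitrarily. For $h=0,1,\dots,N-1$ in turn we perform three steps.

\begin{enumerate}[(a)]
\item We choose lifts $\hat k_i$, over $\{\lambda=h\}$, of the factors $k_i$ of the words $w_j$. First choose them arbitrarily where they are not pivots. Now suppose that the pivot of $(j,\omega)$ has level $h$. By \eqref{pivot}, $t_j$ has been lifted over $\omega$ in an earlier step (c). Every factor of $w_j$ other than the pivot has also been lifted over the point where it starts. Define $\hat k_i$ at the pivot by solving the equation $t_j=w_j$ for it. The result is a lift of $k_i$, because this equation holds in $Q$.

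\item The set $\{\lambda=h\}$ is $K$-invariant. Using Proposition \ref{prop:hall}, we amplify the model and lift the letters of $K$ over this set, so that the words $k_i$ take the values $\hat k_i$ outside a set of measure $\eps/N$.

\item For $j=1,\dots,m$ in turn, we lift $t_j$ over $\{\mu_j=h\}$. If $\mu_j(\omega)\le h$, then all letters of $g_j$ have already been lifted along the path from $\omega$. Indeed, those not in $A$ or $L$ are letters of $K$ or inner letters $t_i$ with $i<j$, and each of these joins two points of the same level, which is at most $h$. So if $\omega$ and $\omega g_j$ lie in $\{\mu_j\le h\}$, then a lift of $t_j$ over either point determines one over the other, through the equation $g_jt_j=t_ja$.

On each $j$-string we use this to extend the lift from the interval $\{\mu_j<h\}$ to the interval $\{\mu_j\le h\}$. If the smaller interval is empty, we begin with an arbitrary lift over the first point of the larger. Outside the $j$-strings we choose any lift.
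\end{enumerate}

Each step involves only finitely many measurable sets, so at the end every generator has a lift over $\Omega$. The relation $g_jt_j=t_ja$ holds over all points of each $j$-string except the last, and so outside a set of measure $3\eps$. The relation $t_j=w_j$ holds over all good points if each factor $k_i$ is interpreted as $\hat k_i$. By (b), the word $k_i$ differs from $\hat k_i$ on a set of measure at most $\eps$. This completes the proof.
\end{proof}

\section{Results for relatively hyperbolic groups}\label{sec:relhyp}

In this section $G$ is a relatively hyperbolic group as in Section \ref{prel:relhyp}, and $E$ is a relatively quasiconvex subgroup. The lemmas below will allow us to enlarge the domain of a height function and to keep it under control in quotients. They are variants of known results, which we prove in the form that we need.

\subsection{Free products and malnormal subgroups}

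\begin{defn}
A loxodromic element $f$ is \emph{transverse} to $E$ if $E\cap x\langle f\rangle x^{-1}=1$ for all $x\in G$. Two loxodromic elements $f,f'$ are \emph{independent} if $f$ is transverse to $\langle f'\rangle$. An \emph{$f$-segment of exponent $n$} is a translate of the part of the axis of $f$ from $1$ to $f^n$.
\end{defn}

\begin{lem}\label{lem:overlap}
For every loxodromic $f$ and every $r$ there is a $D$ with the following property. If $E\cap x\langle f\rangle x^{-1}=1$, then at most $D$ of the points $xf^n$ lie within distance $r$ of geodesics with endpoints in $E$.
\end{lem}
\begin{proof}
By relative quasiconvexity these points lie in $ET$, for a finite set $T$ independent of $x$. No two of them lie in the same coset $Es$, so we may take $D=|T|$.
\end{proof}

We record two consequences. First, since loxodromic cyclic subgroups are relatively quasiconvex, translates of two given axes stay close for a uniformly bounded time unless they have the same endpoints. Secondly, fix quasi-geodesic constants and let $f$ be transverse to $E$. Then:
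\begin{equation}\label{notconj}
\parbox{0.86\textwidth}{an element $z$ which translates along a quasi-geodesic containing an $f$-segment of sufficiently large exponent is not conjugate into $E$.}
\end{equation}
Indeed, if $z\in yEy^{-1}$ then, for large $n$, the segment is uniformly close to the geodesic from $z^{-n}y$ to $z^ny$, whose endpoints lie in $yE$.

The next lemma is a combination theorem of the kind proved in \cite{MP}.

\begin{lem}\label{lem:pingpong}
Let $f$ be loxodromic, and let $x,y\in G$ be such that $E$ meets both $x\langle f\rangle x^{-1}$ and $y^{-1}\langle f\rangle y$ trivially. Put $u=xf^ny$ and $E'=\langle E,u\rangle$. For all large $n$, the subgroup $E'$ is relatively quasiconvex, $E'=E*\langle u\rangle\cong E*\Z$, and every parabolic subgroup of $E'$ is conjugate in $E'$ into $E$. Moreover, a given element which is transverse to $E$ and independent of $f$ is transverse to $E'$ for all large $n$.
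\end{lem}
\begin{proof}
Let $\rho_+$ be the ray which goes from $1$ to $x$ and then follows a translate of the axis of $f$ to $xf^+$. Define $\rho_-$, through $y^{-1}$ to $y^{-1}f^-$, in the same way. Consider the lines obtained by running backwards along $\rho_s$, then along a geodesic $[1,e]$, and then along $e\rho_{s'}$. Here $e\in E$ and $s,s'\in\{+,-\}$, and we require $e\ne1$ if $s=s'$.

These lines are quasi-geodesics with uniform constants. For $e$ far from $1$, this holds because the Gromov products at the two corners are bounded, by Lemma \ref{lem:overlap}. For each of the finitely many remaining $e$, it holds because the two ends of the line are distinct. This follows from the hypothesis when $s=s'$, and from the fact that $f^+\notin Gf^-$ when $s\neq s'$.

Represent $u$ by the path from $1$ to $x$, along an $f$-segment to $xf^n$, and on to $u$. A reduced word in $E*\Z$ then gives a path which locally, on a scale tending to infinity with $n$, lies in translates of the above lines. So for large $n$ all such paths are quasi-geodesics, with constants independent of $n$. Hence $E'\cong E*\Z$. The points of bounded depth on these paths lie near $E'$, so $E'$ is relatively quasiconvex.

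An element of $E'$ which is not conjugate in $E'$ into $E$ translates along one of these quasi-geodesics, and so is loxodromic. Hence a parabolic subgroup of $E'$ consists of elliptic elements of the free product, and lies in a conjugate of $E$. The last statement follows from \eqref{notconj}, applied to the cyclic group generated by the given element.
\end{proof}

Malnormal free subgroups like those of the next lemma go back to \cite{Ol95}.

\begin{lem}\label{lem:malnormal}
Let $f,f'$ be independent loxodromic elements transverse to $E$, and let $u\in G$. Put $\Lambda=\langle f,f'\rangle$. Then there are $z_0\in\Lambda u\Lambda$ and $z_1,z_2\in\Lambda$ which freely generate a malnormal, relatively quasiconvex subgroup $Z$, all of whose non-trivial elements are loxodromic and transverse to $E$. In particular, $\Lambda$ contains infinitely many pairwise independent loxodromic elements transverse to $E$.
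\end{lem}
\begin{proof}
Let $n$ be large, and put $n_{i,s}=10^{4i+s}n$, $h_0=u$ and $h_1=h_2=1$. Define
$$z_i=f^{n_{i,1}}\,(f')^{n_{i,2}}\,h_i\,f^{n_{i,3}}\,(f')^{n_{i,4}}\qquad(i=0,1,2).$$
In a reduced word in the $z_i$, merge adjacent powers of $f$, and adjacent powers of $f'$. We obtain a path made of alternating $f$-segments and $f'$-segments, with exponents at least $n$ in absolute value, joined by paths of bounded length. By independence, for large $n$ all such paths are quasi-geodesics with constants independent of $n$. So $Z$ is free of rank three and quasi-isometrically embedded in $\cX$. It is therefore relatively quasiconvex, and its non-trivial elements are loxodromic. They are transverse to $E$ by \eqref{notconj}.

Suppose that $Z\cap xZx^{-1}\ne1$. Then there are bi-infinite paths $\gamma,\gamma'$ of the above form such that $\gamma$ and $x\gamma'$ have the same endpoints, and so are uniformly close. As axes with different endpoints stay close only for a bounded time, the segments of $\gamma$ correspond, in order, to those of $x\gamma'$. Corresponding segments lie on axes with the same endpoints, and their exponents differ by a bounded amount.

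The absolute exponents $n_{i,2}$ and $n_{i,3}$ occur only in the middle of a letter $z_i^{\pm1}$, and differ from all other absolute exponents by at least $n$. So the two middle segments of a letter $z_i^{\pm1}$ of $\gamma$ correspond to those of a letter $z_i^{\pm1}$ of $x\gamma'$. This gives an element of $ZxZ$ which fixes the endpoints of the axes of both middle segments of $z_i$. It is trivial by independence, and so $x\in Z$. Finally, by malnormality, elements of $\langle z_1,z_2\rangle$ which are independent in $Z$ are independent in $G$.
\end{proof}

\subsection{Dehn filling}

\begin{defn}
A sequence of normal subgroups $N_k\unlhd H$ is \emph{cyclically faithful} if $H/N_k$ is torsion-free for all large $k$ and, whenever $u,v\in H$ and $u\notin\langle v\rangle$, we have $u\notin\langle v\rangle N_k$ for all large $k$.
\end{defn}

Such a sequence eventually avoids any given non-trivial element, and so it eventually meets any given cyclic subgroup trivially. If $H$ is free and the quotients are torsion-free, then it is enough that every non-trivial element be eventually avoided: either $[u,v]\ne1$, or $u$ and $v$ are powers of a single element.

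The following argument is that of \cite[Section 4]{AGM} and \cite{GM21}. We include it because we also need conclusion (iii).

\begin{lem}\label{lem:fill}
Suppose that each conjugate of each peripheral subgroup $H_i$ either lies in $E$ or meets $E$ in a cyclic group. Let $(N_{i,k})_k$ be cyclically faithful in $H_i$. For all large $k$, the image $\overline E$ of $E$ in the corresponding quotient $\overline G$ satisfies the following.
\begin{enumerate}[(i)]
\item The kernel of $E\to\overline E$ is generated by the subgroups $xN_{i,k}x^{-1}$ with $xH_ix^{-1}\le E$.
\item $\overline E$ is relatively quasiconvex.
\item Each infinite intersection of $\overline E$ with a conjugate of $\overline H_i$ contains, with finite index, the image of an intersection of $E$ with a conjugate of $H_i$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix a large integer $R>100\delta$, where $\delta$ is as in Theorem \ref{thm:fill}. For large $k$, the projection of cusped spaces is isometric on the balls of radius $10R$ about points of $G$. Let $M\unlhd E$ be the subgroup described in (i), and let $e\in E$ be closest to $1$ in its coset $Me$. Join $1$ to $e$ by a geodesic $\gamma$ whose excursions into horoballs are standard. Call an excursion from $x$ to $xh$, where $h\in H_i$, \emph{long} if $|h|>2^{5R}$.

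We claim that, if $k$ is large (independently of $e$), then $|\overline h|>2^{4R}$ for every long excursion. Suppose instead that $h'\in hN_{i,k}$ has $|h'|\le2^{4R}$. If $xH_ix^{-1}\le E$, then $xh'h^{-1}x^{-1}e\in Me$ is closer to $1$ than $e$ is, which is impossible. Otherwise, write $x\in Es$ and $xh\in Es'$, with $s,s'$ in a fixed finite set. Then $h$ lies in $H_i\cap s^{-1}Es'$, which is a coset $Ch_0$ of the cyclic group $C=H_i\cap s^{-1}Es$. There are only finitely many possibilities for $C$, $h_0$ and $h'$. So for large $k$, the relation $h'h_0^{-1}\in CN_{i,k}$ forces $h'\in Ch_0$. Then $h'h^{-1}\in C\cap N_{i,k}=1$, a contradiction. This proves the claim.

Project $\gamma$, and replace the image of each long excursion by a standard geodesic of the quotient horoball. By the claim, these geodesics reach depth at least $3R$. A subpath of length $R$ of the resulting path $\overline\gamma$ is either an isometric image of a subpath of $\gamma$, or part of a standard geodesic at depth at least $R$. So $\overline\gamma$ is an $R$-local geodesic. It is therefore a quasi-geodesic with constants depending only on $\delta$, and its endpoints are distinct unless $e=1$ \cite[III.H.1.13--14]{BH}. This proves (i). The points of bounded depth on $\overline\gamma$ lie near $\overline E$, which proves (ii).

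For (iii), let $T$ be the stabiliser in $\overline E$ of a horoball $\mathcal H$, and suppose that $T$ is infinite. A quasi-geodesic $\overline\gamma$ from $1$ to an element of $T$ lies in the interior of $\mathcal H$, apart from initial and final parts of bounded length. Hence, with finitely many exceptions, $\gamma$ consists of two paths of bounded length and one excursion into a horoball $\mathcal H'$ lying over $\mathcal H$. Both $\mathcal H'$ and $e^{-1}\mathcal H'$ are within a bounded distance of $1$, so they belong to a finite set. Two elements $e$ giving the same pair of horoballs lie in the same coset of the stabiliser of $\mathcal H'$ in $E$. Thus $T$ is covered by finitely many cosets of images of such stabilisers, and by B.~H.~Neumann's lemma one of these images has finite index in $T$.
\end{proof}

\section{Groups with two conjugacy classes}\label{sec:main}

We now collect the properties which will be preserved throughout the construction.

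\begin{defn}\label{def:stage}
A \emph{stage} is a group $P$, with an admissible presentation \eqref{pres} and a height function $\chi:E\to\Z$ on $P$ itself, such that:
\begin{enumerate}
\item[(S1)] $P$ is torsion-free and hyperbolic relative to $J$, and $J$ is the iterated HNN extension of $A*K$ given by the inner letters $t_j$ and their relations $t_j^{-1}g_jt_j=a$;
\item[(S2)] $E$ is relatively quasiconvex, and $E\cap xJx^{-1}$ is cyclic for all $x\in P\setminus E$;
\item[(S3)] the image of $L$ contains two independent loxodromic elements transverse to $E$.
\end{enumerate}
\end{defn}

For example, $A*K*L$ is a stage, with $m=0$, $E=J=A*K$ and $\chi=0$.

\begin{prop}\label{prop:sofic}
Every stage is sofic.
\end{prop}
\begin{proof}
Let $N_k$ be the normal closure in $J$ of the $k$th term $\gamma_k(K)$ of the lower central series of $K$. We first show that $(N_k)$ is cyclically faithful. The sequence $(\gamma_k(K))$ is cyclically faithful in $K$, as is the trivial sequence in $A$. So it is enough to check that the property passes to a free product, and to an HNN extension over infinite cyclic subgroups.

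For large $k$, the quotient is the corresponding free product or HNN extension of the quotients of the vertex groups, and so is torsion-free. Any given reduced word stays reduced for large $k$, and so any given non-trivial element stays non-trivial. Now let $u\notin\langle v\rangle$. After conjugating, $v$ is cyclically reduced. Suppose that $v$ lies in a vertex group. If $u$ lies in the same vertex group we use the hypothesis; if not, $u$ stays outside it for large $k$. If $v$ does not lie in a vertex group, then comparing lengths shows that $u\in v^nN_k$ is possible only for $n$ in a fixed finite set. Each of these cases is excluded for large $k$.

Let $1\neq g\in P$, and let $Q$ be the quotient of $P$ by the normal closure of $N_k$, with $k$ large. By Theorem \ref{thm:fill}, $g$ survives in $Q$, and $Q$ is torsion-free and hyperbolic relative to $\overline J=J/N_k$. In particular $A$ embeds in $Q$, while the image of $K$ is nilpotent. The only conjugates of $J$ lying in $E$ are its conjugates under $E$, so by Lemma \ref{lem:fill}(i), $\chi$ descends to a height function $\overline E\to\Z$.

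A torsion-free virtually cyclic group is cyclic. So by Lemma \ref{lem:fill}(iii), if $\overline E\cap x\overline Jx^{-1}$ is not cyclic, then it contains a conjugate of $\overline J$ under $\overline E$. As $\overline J$ is malnormal, this forces $x\in\overline E$. Thus Theorem \ref{thm:criterion} applies, and $g$ survives in a sofic quotient of $P$. Hence $P$ is residually sofic, and so sofic.
\end{proof}

\begin{prop}\label{prop:step}
Let $P$ be a stage. Let $g$ be either a non-trivial element of $J$, or a loxodromic element which generates a maximal cyclic subgroup. Then we may add to \eqref{pres} a letter $t$ and relations $t^{-1}gt=a$ and $t=w$, for a suitable word $w$, so that the result is again a stage.
\end{prop}
\begin{proof}
If $g\in J$, we declare $t$ to be inner and write $g$ as a word in the generators of $J$. Otherwise we write $g$ as a word in $X$.

In the first two steps we enlarge $E$ finitely many times by Lemma \ref{lem:pingpong}, extending $\chi$ to each new free factor. This preserves (S2), by the statement about parabolic subgroups and the malnormality of $J$. It also preserves (S3). Indeed, by Lemma \ref{lem:malnormal}, before each enlargement we may choose the two elements in (S3) to be independent of the element $f$ being used.

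\emph{Step 1: condition \textup{(H1)}.} If $g\in J$ this holds with $c=1$. Otherwise, consider in turn each prefix $q$ of $g$. If $E\cap q^{-1}\langle g\rangle q=1$, adjoin $q^{-1}g^nq$ to $E$, for large $n$, and give it height $0$. At the end there is a $c\ge1$ such that $q^{-1}g^cq\in E$ for all prefixes $q$ of $g$, and hence for all prefixes of $g^c$.

\emph{Step 2: condition \textup{(H2)}.} Let $q_1,\dots,q_r$ be the proper prefixes of $g^c$, and let $k_{i_1},\dots,k_{i_r}$ be distinct words \eqref{ki} which have not yet been used. Starting from the empty word $W_0$, we define words $W_1,\dots,W_r$. Given $W_{s-1}$, choose a word $f_s$ in the letters of $L$ which represents a loxodromic element transverse to the current $E$. For large $n_s$, adjoin $q_s^{-1}W_{s-1}f_s^{n_s}$ to $E$ and give it height $1$. Then put
$$W_s=W_{s-1}f_s^{n_s}k_{i_s}.$$
Condition (H2) now holds for any word $w$ which begins with $W_r$.

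\emph{Step 3: the HNN extension.} Let $P'=\langle P,t\mid t^{-1}gt=a\rangle$, which is torsion-free. If $t$ is inner, put $J'=\langle J,t\rangle$ and $E'=\langle E,t\rangle$. Then $J'$ is an HNN extension of $J$, and $P'=P*_JJ'$. By the normal form theorem $E'=E*_JJ'$ and $E'\cap P=E$, and we extend $\chi$ by $\chi(t)=0$. If $t$ is not inner, put $J'=J$ and $E'=E$. We check (S1)--(S3) for $P'$, $J'$ and $E'$.

When $t$ is not inner, add $\langle g\rangle$ to the peripheral structure of $P$, by Theorem \ref{thm:change}(i). In either case, $P$ acts cocompactly on a fine hyperbolic graph $\Gamma$ with trivial edge stabilisers, whose non-trivial vertex stabilisers are the conjugates of the peripheral subgroups. By \cite{MPW}, relative quasiconvexity of $E$ is equivalent to its acting cocompactly on a connected, quasi-isometrically embedded subgraph $\Gamma_E$. We may assume that $\Gamma_E$ contains the vertex $o$ fixed by $J$.

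As in \cite{BW}, $P'$ acts on a tree of copies of $\Gamma$ glued at cut vertices. This graph is fine and hyperbolic, and it shows that $P'$ is hyperbolic relative to $J'$. The copies of $\Gamma$ in $E'\Gamma$ meet each other only in the orbit $E'o$, and the stabiliser of $\Gamma$ in $E'$ is $E$. Hence $E'\Gamma_E$ is connected and quasi-isometrically embedded, and $E'$ is relatively quasiconvex. A non-trivial element fixes at most one vertex. So a vertex with non-trivial stabiliser in $E'$ lies in $E'\Gamma$, since otherwise its projection to $E'\Gamma$ would be a second fixed vertex. If it is not in $E'o$, then it lies in just one copy in $E'\Gamma$. Its stabiliser is then conjugate to the stabiliser in $E$ of a vertex of $\Gamma\setminus Eo$, which is cyclic. This gives (S1) and (S2).

Let $f,f'$ be as in (S3) for $P$. They are transverse to $E$, which contains $J$ and $g^c$. So their non-trivial powers fix only the vertex $P$ of the Bass--Serre tree of $P'$ (of the amalgam, if $t$ is inner). An elliptic element of $E'$ is conjugate into $E$ or $J'$. It follows that in $P'$ the elements $f,f'$ are loxodromic, independent and transverse to $E'$.

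\emph{Step 4: eliminating $t$.} Apply Lemma \ref{lem:malnormal} in $P'$, with $u=W_r^{-1}t$, to obtain $Z=\langle z_0,z_1,z_2\rangle$. By Theorem \ref{thm:change}(i), $P'$ is hyperbolic relative to $\{J',Z\}$, and $E'$ is still relatively quasiconvex. It meets all conjugates of $Z$ trivially. Let $N_k$ be the normal closure in $Z$ of $z_0^{-1}U_k(z_1,z_2)$. Then $Z/N_k$ is free on $z_1,z_2$. By small cancellation, each non-trivial element of $Z$ lies outside $N_k$ for large $k$, so $(N_k)$ is cyclically faithful.

Let $\overline P$ be the quotient of $P'$ by the normal closure of $N_k$, with $k$ large. As $z_0\in L\,W_r^{-1}t\,L$ and $z_1,z_2\in L$, the one new relation is equivalent to $t=W_r\ell$, for a word $\ell$ in the letters of $L$. So $\overline P$ has an admissible presentation of the required form, with $w=W_r\ell$.

We apply Theorem \ref{thm:fill} and Lemma \ref{lem:fill}, taking the trivial normal subgroup of $J'$. The group $\overline P$ is torsion-free and hyperbolic relative to $\{J',Z/N_k\}$. The subgroup $E'$ embeds in it, so $\chi$ is a height function on $\overline P$. The image of $E'$ is relatively quasiconvex. By Lemma \ref{lem:fill}(iii), it meets all conjugates of $Z/N_k$ trivially, and it meets $xJ'x^{-1}$ in a cyclic group unless it contains $x$. Theorem \ref{thm:change}(ii) now gives (S1) and (S2). Finally, $Z/N_k$ is malnormal and meets the conjugates of $J'$ trivially, so $z_1$ and $z_2$ satisfy (S3).
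\end{proof}

\begin{thm}\label{thm:main}
Every countable torsion-free sofic group embeds in a finitely generated, torsion-free sofic group with exactly two conjugacy classes.
\end{thm}
\begin{proof}
By \cite{NN}, the given group $H$ embeds in a non-trivial $2$-generated subgroup $A$ of the unrestricted wreath product $(H\operatorname{Wr}\Z)\operatorname{Wr}\Z$. This subgroup is torsion-free, and it is sofic by \cite{ABFG}. Fix $1\ne a\in A$, and list the elements of the stage $P_0=A*K*L$ as $h_1,h_2,\dots$, with each element appearing at least twice.

Suppose that the stage $P_{n-1}$ has been constructed, and consider the image of $h_n$ in it. If this is trivial, put $P_n=P_{n-1}$. If it is conjugate to a non-trivial element $g\in J$, let $P_n$ be given by Proposition \ref{prop:step} for $g$. If it is loxodromic, apply the same proposition to a generator $g$ of the maximal cyclic subgroup containing it. In this last case $h_n$ becomes conjugate to a power of $a$, and so is not loxodromic at any later stage.

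Each new letter equals a word in $X$, so the maps $P_{n-1}\to P_n$ are surjective, and their direct limit $G$ is generated by $X$. The group $A$ embeds in every stage, and therefore in $G$. By construction, every non-trivial element of $G$ is conjugate to $a$, which has infinite order. Finally, $G$ is sofic, being a direct limit of groups which are sofic by Proposition \ref{prop:sofic}.
\end{proof}

\begin{cor}\label{cor:main}
There are continuum many pairwise non-isomorphic finitely generated sofic groups $G$ of exponential growth such that $|C_{G,X}(n)|=2$ for every finite generating set $X$ and every $n\ge1$. None of them is locally embeddable into finite groups.
\end{cor}
\begin{proof}
There are continuum many finitely generated torsion-free soluble groups \cite{Hall54}, and they are sofic. Each embeds in a group $G$ constructed above, and each such $G$ has only countably many finitely generated subgroups. The groups $G$ contain $K$, so they have exponential growth.

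For the last statement we use Higman's argument \cite{Hig}. There are $s,t\in G$ with $t^{-1}at=a^2$ and $s^{-1}as=t$. If these relations held in a finite group with $a\ne1$, then $a$ and $t$ would have the same order $n>1$, and $n$ would divide $2^n-1$. If $p$ is the least prime dividing $n$, then the order of $2$ modulo $p$ would divide $\gcd(n,p-1)=1$, which is impossible.
\end{proof}

\section{Reflections and open questions}

For the groups of Corollary \ref{cor:main} the quotient \eqref{ratio} equals $2/|\B_{G,X}(n)|$, so soficity, unlike residual finiteness, allows the extreme gap between conjugacy growth and standard growth. Our groups contain free subgroups, and we could not decide whether this is necessary for a sofic example. In particular, we leave the following open.

\begin{quR}
Is there an infinite, finitely generated amenable group with finitely many conjugacy classes?
\end{quR}

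Our groups have eight generators, and we used torsion-freeness throughout Sections \ref{sec:relhyp} and \ref{sec:main}. Osin's theorem \cite[Theorem 1.1]{Osin10} needs only two generators and allows torsion.

\begin{quR}
Does every countable sofic group embed in a $2$-generated sofic group, with the same finite orders of elements, in which any two elements of the same order are conjugate?
\end{quR}

Finally, Agol's theorem enters the proof only through Lemma \ref{lem:finite}, which is a statement about finite permutation groups. It would be interesting to find words with the same property by an elementary argument.

\end{document}
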